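# Generic compactness for the conformal method, and its failure when the mean curvature changes sign

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the vacuum conformal constraint equations on an arbitrary closed oriented 3-manifold, with no smallness, symmetry or Yamabe assumption. For an open dense set of metrics and mean curvatures we prove an a priori bound for all solutions. If moreover the mean curvature changes sign, we prove that the degree is zero and that large generic TT-tensors admit no solution. In the Yamabe-positive case, the Holst–Nagy–Tsogtgerel–Maxwell solution is then always accompanied by a second one. For generic seed data with sign-changing mean curvature, the number of solutions is finite and even, so it is never one.

## 1. Introduction

Let $M$ be a closed, connected, oriented 3-manifold. *Seed data* consist of a metric $g$, a function $\tau$ and a trace-free, divergence-free (TT) symmetric tensor $\sigma$. All seed data are smooth and carry the $C^\infty$ topology. Put
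$$\kappa=\tfrac23,\qquad LW=(\mathcal L_Wg)^\circ,\qquad \Delta_L=\operatorname{div}L,$$
where $^\circ$ denotes the trace-free part. The conformal method asks for a function $\varphi>0$ and a vector field $W$ such that
$$-8\Delta\varphi+R\varphi+\kappa\tau^2\varphi^5=|\sigma+LW|^2\varphi^{-7},\qquad \Delta_LW=\kappa\varphi^6d\tau. \tag{1}$$
Then $\hat g=\varphi^4g$ and $\hat K=\varphi^{-2}(\sigma+LW)+\frac\tau3\hat g$ solve the vacuum Einstein constraints. The central question is whether this parametrizes initial data, that is, how many solutions (1) has when $\tau$ is far from constant.

### Previous results

The case of constant $\tau$ was settled by Isenberg [I]. Far from it, the following is known.

* **Small TT-tensors.** If $g$ is Yamabe positive without conformal Killing fields and $\sigma\ne0$ is small, a solution exists (Holst–Nagy–Tsogtgerel [HNT], Maxwell [M1]). Gicquaud and Nguyen [GN] extended this to scalar fields. Uniqueness has been proved among solutions of small volume, under additional conditions on $\sigma$ (Gicquaud [G], Coudray–Gicquaud [CG]). Maxwell [M1] singled out existence for generic large data, and uniqueness, as open problems.
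* **The limit equation.** If $\tau$ has no zeros, Dahl, Gicquaud and Humbert [DGH] obtain existence and compactness provided a family of limit equations has no nonzero solution. They verify this for a $C^0$-dense set of metrics. Anderson [A] gave a degree-theoretic treatment.
* **Counterexamples.** Nguyen [N1, N2] proved nonexistence and nonuniqueness results for high powers of positive functions $\tau$ satisfying $|L(d\tau/\tau)|\le c|d\tau/\tau|^2$.
* **Symmetric models.** For sign-changing $\tau$, large-data results concern symmetric examples. Maxwell's model [M2] and the numerics of Dilts–Holst–Kozareva–Maxwell [DHKM] exhibit several solutions for small $\sigma$ and none for large $\sigma$. In a Yamabe-negative example, however, [DHKM] always found solutions. See [S] for spherical symmetry.

### New results

Call $\tau$ *regular* if $0$ is a regular value. Then $\Sigma=\tau^{-1}(0)$ is a surface, nonempty exactly when $\tau$ changes sign. Regular functions form an open dense set.

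**Theorem A (generic compactness).** *There is an open set $\mathcal G$ of pairs $(g,\tau)$ such that, for every regular $\tau$, the metrics $g$ with $(g,\tau)\in\mathcal G$ are dense, and such that the following holds. If $(g,\tau)\in\mathcal G$ and $\|\sigma\|_\infty\le\Lambda$, then all solutions of (1) satisfy $\varphi\le C(g,\tau,\Lambda)$, with $C$ locally uniform in $(g,\tau)$. For $\sigma\neq0$ the set of solutions is compact.*

**Theorem B (sign-changing mean curvature).** *Let $(g,\tau)\in\mathcal G$ and suppose that $\tau$ changes sign.*

1. *There is a closed subspace $\mathcal B$ of infinite codimension in the TT-tensors with the following property. If $\sigma\notin\mathcal B$, then (1) has no solution for $(g,\tau,\lambda\sigma)$ when $|\lambda|$ is large.*
2. *For every $\sigma\ne0$, the Leray–Schauder degree of (1) is zero. In particular, a nondegenerate solution is never unique.*
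3. *If $g$ is Yamabe positive, then (1) has at least two solutions for every $\sigma\neq0$ with $\|\sigma\|_\infty$ small, and at least one solution for $\sigma=0$.*

Here *nondegenerate* means that the linearization of (1) in $(\varphi,W)$ is invertible.

**Theorem C (parity).** *For an open dense set of seed data, (1) has finitely many solutions, all nondegenerate. For such data, the number of solutions is even if $\tau$ changes sign.*

We first extend the limit equation of [DGH] across $\Sigma$, where it has a singularity of critical strength (§2). The singularity forces overdetermined conditions on $\Sigma$ (§3). A weighted inequality with constant less than one shows that solutions are controlled by finitely many parameters (§4). Together with unique continuation from $\Sigma$ (§5), this lets us remove all homogeneous solutions by perturbing the metric (§6). The theorems follow in §7.

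## 2. The limit equation

From now on $\tau$ is regular. When $g$ has no conformal Killing field, $\Delta_L$ is invertible, and its Green kernel satisfies $|\nabla G(p,q)|\le Cd(p,q)^{-2}$ locally uniformly in $g$. Hence $\Delta_L^{-1}$ maps $L^1$ boundedly to $W^{1,q}$ for $q<3/2$, and compactly to $L^2$. Also, if $\Delta_LW=\kappa\psi^6d\tau$, then for $0<r\le1$
$$|LW(p)|\le Cr\sup_{B(p,r)}\psi^6+Cr^{-2}\int_M\psi^6. \tag{2}$$

A *limit solution* for $(g,\tau,\sigma)$ is a field $W\in W^{1,1}(M)\cap C^1(M\setminus\Sigma)$ such that $S=\sigma+LW$ satisfies
$$f:=\sqrt\kappa\,\frac{|S|}{|\tau|}\in L^1(M),\qquad \operatorname{div}S=f\,d\tau\quad\text{in distributions on all of }M. \tag{3}$$
It is *homogeneous* if $\sigma=0$.

**Lemma 1.** *Let $(g_n,\tau_n)\to(g,\tau)$, where $g$ has no conformal Killing field.*

*(a) Let $(\varphi_n,W_n)$ solve (1) for $(g_n,\tau_n,\sigma_n)$, with $\|\varphi_n\|_\infty+\|\sigma_n\|_\infty\to\infty$. Then $\gamma_n=\int\varphi_n^6+\|\sigma_n\|_\infty\to\infty$. If $\sigma_n/\gamma_n$ converges uniformly to a smooth $\sigma$, there is a limit solution $W$ for $(g,\tau,\sigma)$ with $(\sigma,W)\ne0$.*

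*(b) Homogeneous limit solutions for $(g_n,\tau_n)$ with $\int f_n=1$ subconverge in $L^2$ to one for $(g,\tau)$ with $\int f=1$.*

*Proof.* (a) We drop the index $n$. Suppose that $\gamma$ is bounded and $m=\max\varphi^6\ge1$. Taking $r=m^{-1/3}$ in (2) gives $|\sigma+LW|\le Cm^{2/3}$. Therefore
$$-\Delta\varphi^8\le|\sigma+LW|^2-R\varphi^8\le Cm^{4/3}.$$
The mean value inequality at a maximum point gives
$$m^{4/3}\le Cr^{-3}\int\varphi^8+Cr^2m^{4/3}\le Cr^{-3}m^{1/3}+Cr^2m^{4/3}.$$
Fixing a small $r$ bounds $m$. Hence $\gamma\to\infty$.

Rescale as in [DGH]: let $\psi=\gamma^{-1/6}\varphi$, $S=(\sigma+LW)/\gamma$ and $\varepsilon=\gamma^{-2/3}$. Then $\int\psi^6\le1$ and
$$\kappa\tau^2\psi^{12}=|S|^2+\varepsilon\psi^7(8\Delta\psi-R\psi),\qquad \operatorname{div}S=\kappa\psi^6d\tau. \tag{4}$$
Let $Q=\max\tau^6\psi^6$ be attained at $p$. Then $\Delta\psi\le C\psi/\tau^2$ at $p$. For small $\eta$, (2) with $r=\eta|\tau(p)|$ gives $|\tau|^5|S|\le C\eta Q+C_\eta$ at $p$. Multiplying (4) by $\tau^{10}$, we obtain
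$$\kappa Q^2\le(C\eta Q+C_\eta)^2+C\varepsilon Q^{4/3}.$$
So $Q$ is bounded. Along a subsequence, $W/\gamma$ therefore converges weakly in $W^{1,q}$ and in $C^1_{\rm loc}(M\setminus\Sigma)$. Let $S_\infty$ be the limit of $S$.

Fix $p\notin\Sigma$ and a small ball around $p$. For large fixed $K$, the function $\psi-Kd(p,\cdot)^2$ has an interior maximum on this ball, at some $p'$. There $\psi(p')\ge\psi(p)$ and $\Delta\psi\le CK$, so
$$\kappa\tau(p')^2\psi(p)^{12}\le|S(p')|^2+C_K\varepsilon.$$
Minimizing $\psi+Kd(p,\cdot)^2$ gives the corresponding lower bound. Letting $n\to\infty$ and then shrinking the ball, we find that $\kappa\psi^6\to f=\sqrt\kappa|S_\infty|/|\tau|$ off $\Sigma$, pointwise and locally boundedly.

Thus $f\in L^1$, and the measures $\kappa\psi^6$ subconverge to $f+\mu$, with $\mu\ge0$ supported on $\Sigma$. Test $\operatorname{div}S_\infty=(f+\mu)d\tau$ against $\zeta(\tau/\delta)\nabla\tau$, where $0\le\zeta\in C_c^\infty(-1,1)$ and $\zeta(0)=1$. This gives
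$$\int|d\tau|^2d\mu\le\frac C\delta\int_{|\tau|<\delta}|S_\infty|\le C\int_{|\tau|<\delta}f\longrightarrow0.$$
So $\mu=0$ and (3) holds. The normalization $\kappa^{-1}\int f+\|\sigma\|_\infty=1$ passes to the limit.

(b) The $W^{1,q}$ bound and interior elliptic estimates give subconvergence in $L^2$ and in $C^1_{\rm loc}(M\setminus\Sigma)$. The last paragraph then applies to the measures $f_n$. ∎

## 3. Conditions on the zero set

Assume $\Sigma\ne\emptyset$. Near $\Sigma$ write $g=dx^2+g_x$, where $x$ is the signed distance, with the sign of $\tau$. Let $j=j_x$ be the complex structure of $g_x$, and let $H=\frac12\operatorname{tr}(g_x^{-1}g_x')$. A prime denotes $\partial_x$.

For a trace-free symmetric tensor $S$, put $S_0=S(\partial_x,\partial_x)$. Let $S_1$ be the tangential vector dual to $S(\partial_x,\cdot)$, and let $S_2=j\,(S|_{T\Sigma})^\circ$, an endomorphism of $T\Sigma$. If $W=v\partial_x+Z$ with $Z$ tangential, then $S=LW$ has
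$$S_0=\tfrac43v'-\tfrac23(\operatorname{div}Z+Hv),\qquad S_1=Z'+\nabla v,\qquad S_2=\mathcal L_Zj+vj'.$$
Here $\operatorname{div}$ and $\nabla$ are tangential. Differentiating the last equation and eliminating $v'$ and $Z'$ gives
$$S_2'-\mathcal L_{S_1}j-\tfrac34S_0j'=-\mathcal L_{\nabla v}j+\mathcal L_Zj'+\tfrac12(\operatorname{div}Z+Hv)j'+vj''. \tag{5}$$

Let $\mathfrak S$ be the rank-two bundle of endomorphisms anticommuting with $j_0$, and let $\pi$ be the orthogonal projection onto it. At $x=0$, define
$$J(S)=\big(S_2,\ \pi[\text{left side of (5)}]\big),\qquad \mathcal P(v,Z)=\big(\mathcal L_Zj+vj',\ \pi[\text{right side of (5)}]\big).$$
Thus $J(LW)=\mathcal P(W|_\Sigma)$ for smooth $W$.

The operator $\mathcal P:H^2\to H^1\times L^2$ has principal part $(\mathcal L_Zj,-\mathcal L_{\nabla v}j)$, whose symbol is injective. So $\mathcal P$ has finite-dimensional kernel and closed range, and $u$ is smooth whenever $\mathcal Pu$ is. Call $(g,\tau)$ *rigid* if $\ker\mathcal P=0$ or $\Sigma=\emptyset$.

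**Lemma 2.** *The range of $\mathcal P$ has infinite codimension. Rigidity is an open condition, and for each $\tau$ it holds for a dense set of $g$.*

*Proof.* Take a chart $(y_1,y_2)$ on $\Sigma$. Let $k_0\ne0$ be a section of $\mathfrak S$ supported in the chart and pointwise orthogonal to the symbol of $v\mapsto\mathcal L_{\nabla v}j$ at $dy_1$. Put $k_n=\cos(ny_1)k_0$. We claim that
$$\liminf_n\operatorname{dist}\big((0,k_n),\operatorname{Ran}\mathcal P\big)>0. \tag{6}$$
Otherwise, along a subsequence, $\mathcal Pu_n-(0,k_n)\to0$ with $u_n$ bounded in $H^2$. By the choice of $k_0$, the second component $\mathcal P_2$ satisfies $\|\mathcal P_2^*k_n\|_{H^{-2}}=O(1/n)$. So $\langle\mathcal P_2u_n,k_n\rangle\to0$, which forces $\|k_n\|_{L^2}\to0$, a contradiction. Since $k_n\rightharpoonup0$, (6) gives infinite codimension.

The dimension of $\ker\mathcal P$ is upper semicontinuous, which gives openness. For density, take $g$ minimizing this dimension in a given open set of metrics. We can vary $j'$ and $\pi j''$ at $x=0$ freely in $\mathfrak S$, keeping $g|_\Sigma$ and $H|_\Sigma$ fixed. This replaces $\mathcal P$ by a family $\mathcal P+t\mathcal Q$ whose kernels have constant dimension for small $t$. Each $u=(v,Z)\in\ker\mathcal P$ is therefore a limit of elements $u_t\in\ker(\mathcal P+t\mathcal Q)$, and
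$$\mathcal Qu=-\lim\mathcal Pu_t/t\in\operatorname{Ran}\mathcal P.$$

Varying $\pi j''$ shows that $(0,vk)\in\operatorname{Ran}\mathcal P$ for all $k$. By (6), $v=0$. Varying $j'$ now shows that $(0,\pi\mathcal L_Zk+\frac12(\operatorname{div}Z)k)\in\operatorname{Ran}\mathcal P$ for all $k$. If $Z\neq0$, choose a chart in which $Z=\partial_{y_1}$ and take $k=n^{-1}\sin(ny_1)k_0$. This contradicts (6). ∎

**Lemma 3.** *Every limit solution satisfies $\mathcal P(W|_\Sigma)=-J(\sigma)$. If $(g,\tau)$ is rigid and $W$ is homogeneous, then $W1_{\{\tau>0\}}$ and $W1_{\{\tau<0\}}$ are homogeneous limit solutions.*

*Proof.* Let $\nu=\nabla\tau/|\nabla\tau|$. For small $t>0$ set
$$a(t)=\int_{\tau=t}\frac{S(\nu,\nu)}{|\nabla\tau|},\qquad b(t)=\int_{\tau=t}\frac{\sqrt\kappa|S|}{|\nabla\tau|}.$$
If $S^\perp$ is the part of $S$ orthogonal to $(\nu\otimes\nu)^\circ$, then $\kappa|S|^2=S(\nu,\nu)^2+\kappa|S^\perp|^2$. In particular $|a|\le b$.

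Testing (3) against $\zeta(\tau)\nabla\tau/|\nabla\tau|^2$ gives $a'=b/t+O(b)$. Since $b/t$ is integrable, $a(0^+)=0$. Moreover $a'\ge(1/t-C)b\ge b/2t$. Hence
$$a\ge0,\qquad (e^{Ct}a/t)'\ge\frac{b-a}{2t^2}\ge0.$$
It follows that $a=O(t)$ and that $(b-a)/t^2$ is integrable. So $\int_0^\delta b=O(\delta^2)$ and $\int_0^\delta(b-a)=o(\delta^2)$. By Cauchy–Schwarz,
$$\Big(\int_{0<\tau<\delta}|S^\perp|\Big)^2\le C\int_0^\delta b\int_0^\delta(b-a)=o(\delta^4).$$
Since $\nu=\partial_x+O(x)$, we conclude that
$$\int_{0<x<\delta}|S|=O(\delta^2),\qquad\int_{0<x<\delta}|S_2|=o(\delta^2).$$

Apply the formula for $S_2$, and identity (5), to $LW=S-\sigma$. Test both against a smooth section of $\mathfrak S$ times $\delta^{-1}\zeta(x/\delta)$, where $\zeta\in C_c^\infty(0,1)$ has integral one. After integration by parts, the terms containing $S$ tend to zero by these two bounds. Since $W$ has an $L^1$ trace, the remaining terms give $\mathcal P(W|_\Sigma)=-J(\sigma)$.

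In the rigid homogeneous case $W|_\Sigma=0$. So $W1_{\{\pm\tau>0\}}\in W^{1,1}$ and $L(W1_{\{\pm\tau>0\}})=S1_{\{\pm\tau>0\}}$. The divergence of this tensor has no boundary term, because $\delta^{-1}\int_{|\tau|<\delta}|S|\to0$. ∎

The symmetry $(\tau,W)\mapsto(-\tau,-W)$ exchanges the two sides. In §§4–5 we therefore work on $\Omega=\{\tau>0\}$, and we write $\varrho=\operatorname{dist}(\cdot,\Sigma)$.

A homogeneous limit solution lies in $L^2$. For $p$ near $\Sigma$, rescaled interior estimates give
$$\varrho^i|\nabla^iW|(p)\le C\varrho(p)^{-3/2}\|W\|_{L^2(B(p,\varrho(p)/2))}\qquad(i\le2), \tag{7}$$
together with the corresponding $C^{2,\alpha}$ bound. In particular, with $\|\cdot\|$ the norm of $L^2(\Omega)$,
$$\|W\|_*:=\|W\|+\|\tau\nabla W\|+\|\tau^2\nabla^2W\|<\infty.$$

## 4. A weighted stability estimate

Near $\Sigma$, the term $|LW|/\tau$ scales like $\Delta_LW$, so it is not a compact perturbation. The next result rests on an explicit constant.

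**Proposition 4.** *Given $(g_0,\tau)$, there are a constant $C$ and a bounded linear map $\Pi:L^2\to\mathbb R^m$ such that the following holds for all $g$ near $g_0$. Let $V$ vanish off $\Omega$, with $\|V\|_*<\infty$, and suppose that*
$$\Delta_LV=f\,d\tau+E\ \text{ on }M,\qquad f\in L^1,\qquad|f|\le\sqrt\kappa|LV|/|\tau|,$$
*where $E\in L^2$ is supported in some ball $B(p,\varrho(p)/2)\subset\Omega$. Then*
$$\|V\|\le C(\|\tau^2E\|+|\Pi V|).$$

### Step 1: a one-dimensional inequality

For real $\chi\in C_c^\infty(0,\infty)$, put $F=\chi''''-2\chi''+\chi$ and
$$I=\int x^4F^2,\qquad I_0=\int x^2\Big[(\chi'''-\tfrac32\chi')^2+\tfrac13(\chi''-2\chi)^2+\tfrac1{12}\chi'^2\Big].$$
We claim that
$$I_0\le\theta^2I,\qquad\theta^2=\tfrac12+\tfrac{29}{18}(1-\log2)<1. \tag{8}$$

Let $h=\chi'+\chi$ and $q=h'+h$, so that $F=q''-2q'+q$. Integration by parts gives
$$I=\int x^4q''^2+(8x^3+2x^4)q'^2+(12x^2+8x^3+x^4)q^2. \tag{9}$$
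Hardy's inequalities $\int x^4q''^2\ge\frac94\int x^2q'^2$ and $\int x^3q'^2\ge\int xq^2$ then yield
$$\int x^2q'^2+4xq^2+4x^2q^2\le I/2. \tag{10}$$

Let $u=\chi''-\chi=h'-h$. Integration by parts also gives
$$I_0=\int x^2(u'^2+\tfrac43u^2)-\chi'^2+\tfrac43\chi^2,$$
$$\int x^2u^2=\int x^2q^2+4xh^2,\quad \int x^2u'^2=\int x^2q'^2+4xh'^2,\quad\int xq^2=\int x(h'^2+h^2)-h^2.$$
Combining these identities,
$$I_0=\int\big(x^2q'^2+4xq^2+\tfrac43x^2q^2\big)+I_1,\qquad I_1=\int4h^2+\tfrac43xh^2-\chi'^2+\tfrac43\chi^2.$$
Substitute $h=\int_0^xe^{s-x}q(s)ds$ and $\chi=\int_0^x(x-s)e^{s-x}q(s)ds$. This gives
$$I_1=\iint e^{-|s-t|}\Big(\tfrac{29}{12}+\tfrac54|s-t|+\tfrac23\min(s,t)\Big)q(s)q(t)\,ds\,dt\le\tfrac{29}{12}\Big(\int|q|\Big)^2+\tfrac83\int x^2q^2.$$
Here we used $\iint\min(s,t)|q(s)q(t)|=\int(\int_x^\infty|q|)^2\le4\int x^2q^2$.

Finally, $q(x)=\int_x^\infty(t-x)e^{x-t}F(t)dt$. Hence $\int|q|\le\int t^2|F(t)|\big(\int_0^1se^{-st}ds\big)dt$, and by Cauchy–Schwarz
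$$\Big(\int|q|\Big)^2\le I\int_0^1\!\!\int_0^1\frac{ss'}{s+s'}\,ds\,ds'=\tfrac23(1-\log2)\,I.$$
Together with (10), this proves (8).

### Step 2: the Euclidean half-space

Use coordinates $(x,y)\in\mathbb R\times\mathbb R^2$, with $\tau=x$. Let $V$ have compact support in $\{x\ge0\}$, with $\|V\|_*<\infty$. Write the distribution $\Delta_LV$ on $\mathbb R^3$ as $(F_0,F^T)$, its normal and tangential parts. Put
$$\mathcal E=\|F^T\|_{H^{-2}(\mathbb R^3)}+\|x^2F^T\|+\|V\|_{H^{-2}(\mathbb R^3)}.$$
We claim that
$$\|V\|_*\le C(\|x^2F_0\|+\mathcal E),\qquad\sqrt\kappa\,\|xLV\|\le\theta\|x^2F_0\|+C\mathcal E. \tag{11}$$

Take the Fourier transform in $y$, and rescale $x$ so that the frequency $\xi$ has length one. Since $\|\Delta^{-1}F^T\|_{L^2(\mathbb R^3)}\le C\mathcal E$, it suffices by Plancherel to prove the resulting one-dimensional estimates.

Let $X^s$ be the space of distributions $u$ supported in $[0,\infty)$ with $x^iu\in H^{s+i}(\mathbb R)$ for $i=0,1,2$. We use the following elementary facts.

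* The norm for $i=1$ is controlled by the other two, by interpolation.
* The $X^0$ norm is equivalent to the one-dimensional form of $\|\cdot\|_*$.
* The map $\partial+1:X^s\to X^{s-1}$ is an isomorphism, as one sees by commuting $x$ with $(\partial+1)^{-1}$.
* $C_c^\infty(0,\infty)$ is dense in $X^s$, by one-sided mollification and cutoff.

Write $\hat V=(v,\ iw\xi+\omega\xi^\perp)$, with $v,w,\omega\in X^0$. The corresponding components of $\Delta_LV=\Delta V+\frac13\nabla\operatorname{div}V$ are
$$F_0=\tfrac43v''-v-\tfrac13w',\qquad F_\parallel=w''-\tfrac43w+\tfrac13v',\qquad F_\perp=\omega''-\omega.$$
Commuting $x$ with $(\partial^2-1)^{-1}$ gives $\|\omega\|_{X^0}\le C\|F_\perp\|_{X^{-2}}$. With $r=(\partial+1)^{-3}F_\parallel$, the pair
$$(v_1,w_1)=(\tfrac{45}4r'+13r,\ r'-\tfrac34r)$$
has the same $F_\parallel$ as $(v,w)$, and its $X^0$ norm is at most $C\|F_\parallel\|_{X^{-2}}$. Subtracting these contributions, we may assume that $\omega=0$ and $F_\parallel=0$.

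Set $\chi=-v-3w'$, the classical Love–Galerkin potential of elasticity. Then $w=-\chi'/4$ and $v=\frac34\chi''-\chi$. It follows that $\chi\in X^2$ and $F_0=\chi''''-2\chi''+\chi$. The tensor $LV$ has

* normal component $\chi'''-\frac32\chi'$,
* mixed component $i(\frac12\chi''-\chi)\xi$,
* tangential trace-free part $\operatorname{diag}(\chi'/4,-\chi'/4)$.

Thus $\kappa\|xLV\|^2=I_0$ and $\|x^2F_0\|^2=I$. By (9) and Hardy's inequality, $\|\chi\|_{X^2}^2\le C\|q\|^2_{X^0}\le CI$. Now (11) follows from (8) by density, applied to real and imaginary parts.

### Step 3: proof of Proposition 4

Put $N(V)=\|\tau V\|+\|\tau^2\nabla V\|+\|V\|_{H^{-1}(M)}$. Given $\eta>0$, cover $\Sigma$ by finitely many charts $(x,y)$ in which $x$ is a positive constant multiple of $\tau$ and the coefficients of $g$ are $\eta$-close to Euclidean. Let $\zeta$ be a cutoff in one chart, and put $U=\zeta V$.

Then $\Delta_L^{\rm eucl}U$ equals $\zeta(f\,d\tau+E)$, plus a term $\partial^2(bU)$ with $|b|\le C\eta$, plus a first-order operator applied to $V$. In the norm $\|\cdot\|_{H^{-2}}+\|x^2\cdot\|$, the last two terms are at most $C\eta\|U\|_*+C_\eta N(V)$. The form $f\,d\tau$ has no tangential component.

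To bound $\zeta E^T$ in $H^{-2}$, let $\psi\in H^2(\mathbb R^3)\subset C^{1/2}$ have norm one, and pick $z\in\operatorname{supp}\zeta E$. Then
$$\Big|\int\zeta E^T(\psi-\psi(z))\Big|\le C\varrho(p)^{1/2}\|E\|_{L^1}\le C\|\tau^2E\|.$$
Also $|\int\zeta E^T|=|\langle(\Delta_LV)^T,\zeta\rangle|\le C_\eta\|V\|_{H^{-1}}$.

Set $\mathcal R=C\eta\|U\|_*+C_\eta(\|\tau^2E\|+N(V))$. For the field $U$ we have shown $\mathcal E\le\mathcal R$, and the hypothesis on $f$ gives
$$\|x^2F_0\|\le\sqrt\kappa\,\|xL^{\rm eucl}U\|+\mathcal R.$$
Since $\theta<1$, (11) yields $\|U\|_*\le C\mathcal R$. Fix $\eta$ small, sum over the charts, and use interior estimates away from $\Sigma$. We obtain
$$\|V\|_*\le C(\|\tau^2E\|+N(V)).$$

The norm $N$ is compact relative to $\|\cdot\|_*$, by Rellich's theorem and the extra powers of $\tau$. So for any $\epsilon>0$ we have $N(V)\le\epsilon\|V\|_*+C|\Pi V|$, where $\Pi$ records sufficiently many coefficients in an orthonormal basis of $L^2$. Taking $\epsilon$ small completes the proof. ∎

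## 5. Unique continuation from $\Sigma$

**Proposition 5.** *Let $W$ be a homogeneous limit solution that is not identically zero on $\Omega$. There are a constant $K$ and points $p_n\in\Omega$ with $\varrho(p_n)\to0$ such that*
$$0<\sup_{B(p_n,\varrho(p_n)/2)}|W|\le K|W(p_n)|.$$

We first prove a Carleman estimate. It uses the classical div–curl factorization of the Lamé operator, and again the constant matters.

Let $x$ be the distance to a smooth closed surface on a one-sided collar $\{0<x<x_0\}$. Write $\|u\|_\beta=\|x^{-\beta}u\|_{L^2}$, and let $o(1)$ refer to $x_0\to0$ and $\beta\to\infty$. We claim that for $W$ compactly supported in the collar,
$$\|\nabla W\|_{\beta+1}\le(\tfrac12+o(1))\|\Delta_LW\|_\beta. \tag{12}$$

*Proof of (12).* Let $D=d+d^*$ on forms, and let $c$ be Clifford multiplication by $dx$, so that $c^2=-1$. After a unitary trivialization along normal geodesics, $D=c(\partial_x+A_x)+O(1)$, where $A_x$ is tangential, elliptic and self-adjoint. For $v=x^{-\beta}u$ and $B=A_x+\beta/x$,
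$$\|v'+Bv\|^2=\|v'\|^2+\|Bv\|^2+\beta\|v/x\|^2-\langle A_x'v,v\rangle.$$
By ellipticity, the last term is bounded in absolute value by $Cx_0(\|Bv\|^2+\beta\|v/x\|^2)$. Hence
$$\sqrt\beta\,\|u\|_{\beta+1}\le(1+o(1))\|Du\|_\beta,\qquad\|\nabla_{\partial_x}u-\beta u/x\|_\beta\le C\|Du\|_\beta. \tag{13}$$
The Weitzenböck formula gives $\|\nabla v\|\le\|Dv\|+C\|v\|$. Therefore
$$\|\nabla u\|_\beta\le\|Du\|_\beta+(2\beta+C)\|u\|_{\beta+1}\le(2+o(1))\sqrt\beta\,\|Du\|_\beta. \tag{14}$$

Now view $W$ as a 1-form and take $u=dW+\frac43d^*W$. Then
$$Du=-\Delta_LW+2\operatorname{Ric}(W),\qquad|DW-u|\le|u|/4.$$
Put $U=W+\frac x{2\beta}cu$. Since $D(cu)=-cDu-2\nabla_{\partial_x}u+O(|u|)$,
$$DU=(DW-u)-\frac x\beta\Big(\nabla_{\partial_x}u-\frac{\beta u}x\Big)-\frac x{2\beta}cDu+O(|u|/\beta).$$
By (13), $\|DU\|_{\beta+1}\le(\frac14+o(1))\beta^{-1/2}\|Du\|_\beta$. Applying (14) to $U$, with $\beta+1$ in place of $\beta$, gives $\|\nabla U\|_{\beta+1}\le(\frac12+o(1))\|Du\|_\beta$.

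By (13) and (14), $\|\nabla(U-W)\|_{\beta+1}=o(1)\|Du\|_\beta$. The Ricci term is absorbed by applying (13) to $W$. This proves (12). ∎

*Proof of Proposition 5.* Suppose the conclusion fails. Then for each $K>4$ there is $\delta_K>0$ with the following property: every $p\in\Omega$ with $\varrho(p)<\delta_K$ has a point $p'$ within distance $\varrho(p)/2$ such that $|W(p')|\ge K|W(p)|$.

Iterate this, starting from a point $p$ with $W(p)\neq0$. At each step $\varrho$ changes by a factor in $[\frac12,\frac32]$. Since $|W|\le C\varrho^{-3/2}$ by (7), the chain must reach $\{\varrho\ge\delta_K\}$. This takes at least $\log(\delta_K/\varrho(p))/\log\frac32$ steps. Hence $|W|\le C_K\varrho^{\log K/\log(3/2)}$. By (7), $W$ and its first two derivatives vanish to infinite order at $\partial\Omega$.

Near $\Sigma$ we have $|\Delta_LW|\le\frac74|\nabla W|/x$, because $|LW|\le2|\nabla W|$ and $2\sqrt\kappa<\frac74$. The infinite-order vanishing allows us to apply (12) to $\zeta W$, where $\zeta$ is a cutoff equal to $1$ for $x\le x_0/2$. Since $\frac12\cdot\frac74<1$, we get
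$$\|\nabla(\zeta W)\|_{\beta+1}\le C(x_0/2)^{-\beta}.$$
Letting $\beta\to\infty$ shows that $W=0$ for $0<x<x_0/2$.

Inside $\Omega$ we have $|\Delta_LW|\le C|\nabla W|$ locally. Suppose that $W=0$ on a small ball $B(p,r)\Subset\Omega$. The same argument applies outside the spheres $\partial B(p,r')$, with $x_0$ uniform as $r'\uparrow r$. So $W=0$ on a larger ball. Every component of $\Omega$ is adjacent to $\Sigma$, so $W=0$ on $\Omega$. This is a contradiction. ∎

## 6. The homogeneous limit equation is generically trivial

**Proposition 6.** *For each regular $\tau$, the metrics admitting a nonzero homogeneous limit solution form a meagre set.*

Genericity is needed here. On a product of a circle and a surface, let $\tau=\tau(x)$ change sign. Choose $a,b>0$ so that $a\tau_+-b\tau_-$ has mean zero. Then $(a\tau_+-b\tau_-)(dx^2)^\circ$ has the form $LW$ and solves (3).

We use the following substitute for the Sard–Smale theorem.

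**Lemma 7.** *Let $\mathcal Z$ be a set of pairs $(g,W)$, topologized as a Borel subset of a Polish space, with continuous projection to $g$. Suppose that each point of $\mathcal Z$ has an open neighbourhood $\mathcal O$, independent symmetric tensors $k_0,\dots,k_m$ and a linear map $\Pi$ to $\mathbb R^m$ such that*
$$|t|\le C|\Pi(W'-W)|\quad\text{whenever }(g,W),\ \big(g+\textstyle\sum t_ak_a,\,W'\big)\in\mathcal O. \tag{15}$$
*Then the projection of $\mathcal Z$ is meagre.*

*Proof.* The projection of $\mathcal O$ is analytic, so it has the Baire property. By (15), it meets each translate of $\operatorname{span}(k_a)\cong\mathbb R^{m+1}$ in a subset of a Lipschitz image of $\mathbb R^m$. Such a set is meagre. By the Kuratowski–Ulam theorem, the projection of $\mathcal O$ is meagre (see [K, 8.41 and 21.6]). Countably many such $\mathcal O$ cover $\mathcal Z$. ∎

Call $g$ *special* if on some open set it is conformal to one of the following:

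* **(a)** $g_1(z_2,z_3)\exp\big(u(z)\,e(z_2,z_3)\big)$ in some coordinates $z$, where $g_1$ is a metric, $e$ is a $g_1$-symmetric endomorphism and $u$ is a function;
* **(b)** the metric of a spacelike hypersurface in a vacuum spacetime with a nowhere vanishing Killing field.

A metric with a nonzero local conformal Killing field satisfies (a), with $e=0$. The next lemma is a jet count in the spirit of [BCS].

**Lemma 8.** *Special metrics form a meagre set.*

*Proof.* The $k$-jets of conformal classes at a point form a manifold of dimension $5k^3/6+O(k^2)$. We show that the special jets lie in countably many smooth images of manifolds of dimension at most $4k^3/6+O(k^2)$. For large $k$ they are then meagre. Applying this at a countable dense set of points of $M$ proves the lemma.

In case (a), the parameters are the jets of four functions of three variables, namely $z$ and $u$, and of finitely many functions of two variables.

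In case (b), the embedding contributes four functions of three variables. It remains to see that the spacetime contributes $O(k^2)$ parameters. Let $X$ be the Killing field. At a point, suppose that $X$, $\nabla X$ and $\nabla^i\mathrm{Rm}$ for $i<l$ are given. Consider the $l$ derivative indices of $\nabla^l\mathrm{Rm}$. Their antisymmetrizations are determined by the Ricci identities. Their traces are determined by the vacuum identity $\Box\mathrm{Rm}=\mathrm{Rm}*\mathrm{Rm}$. Their contractions with $X$ are determined by $\mathcal L_X\nabla^{l-1}\mathrm{Rm}=0$.

Homogeneous polynomials of degree $l$ annihilated by $\Box$ and $\partial_X$ form a space of dimension $2l+1$. So each order adds $O(l)$ parameters. The $k$-jets of the spacetime metric in normal coordinates therefore lie in a semialgebraic set of dimension $O(k^2)$. ∎

### Proof of Proposition 6 when $\Sigma\ne\emptyset$

By Lemmas 2, 3 and 8, it suffices to treat the set $\mathcal Z$ of pairs in which $g$ has no conformal Killing field and $W$ is a homogeneous limit solution vanishing off $\Omega$, with $\int f=1$. We use the $L^2$ topology for $W$. By Lemma 1(b), $\mathcal Z$ is Borel.

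Put $b_g(W,Y)=\int\langle L_gW,L_gY\rangle\,d\mu_g$. By (3),
$$b_g(W,Y)=0\quad\text{for all }(g,W)\in\mathcal Z\text{ and all smooth }Y\text{ with }Y\tau=0. \tag{16}$$

**Blow-up.** Fix $(g_0,W_0)\in\mathcal Z$. Take $\Pi$ and $m$ from Proposition 4, and the points $p_n$ from Proposition 5. At the point of $\Sigma$ nearest to $p_n$, centre coordinates $(x,y)$ in which $x$ is a positive constant multiple of $\tau$ and $g_0$ is Euclidean at the origin.

Dilate lengths by $1/\varrho(p_n)$, and multiply $W_0$ by a positive constant so that it has length one at $p_n$. The metrics converge locally smoothly to the Euclidean metric, and $p_n\to(1,0,0)$. By Proposition 5 and interior estimates, a subsequence of the fields converges in $C^2$ on a small closed ball $B$ centred at $(1,0,0)$. We may assume that the limit $W_\infty$ has no zero on $B$.

**Test fields.** For $z\notin B$ let
$$Y_z=(0,\ \partial_{y_2}h,\ -\partial_{y_1}h),\qquad h=|\cdot-z|^{-1}.$$
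This field is tangent to the level sets of $x$. It is harmonic and divergence-free, so $\Delta_L^{\rm eucl}Y_z=0$ away from $z$. For $k$ supported in the interior of $B$, integration by parts gives
$$\frac d{dt}\Big|_{0}b_{{\rm eucl}+tk}(W_\infty,Y)=\int_B\langle k,\mathcal TY\rangle,\qquad\mathcal TY=-\nabla_{W_\infty}LY+O(|Y|+|\nabla Y|),$$
where $\mathcal T$ is a linear differential operator with continuous coefficients.

We claim that the tensors $\mathcal TY_z$, for $z\in\{x<0\}$, span an infinite-dimensional subspace of $L^2(B)$. Otherwise, by analyticity in $z$, one finite-dimensional space would contain $\mathcal TY_z$ for all $z\notin B$. Let $z$ approach a point $z_*\in\partial B$ along the normal. The tensor $LY_z$ is nonzero and homogeneous of degree $-3$ about $z$. So its derivative in the direction $W_\infty(z_*)$ is nonzero, analytic and homogeneous of degree $-4$. Therefore $\|\mathcal TY_z\|_{L^2(B)}\to\infty$, while $\mathcal TY_z$ stays bounded outside each neighbourhood of $z_*$. After normalization these tensors tend weakly to zero, which is impossible in finite dimensions.

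We can thus choose linear combinations $Y_0,\dots,Y_m$ of fields $Y_z$ with $z\in\{x<0\}$, and smooth tensors $k_0,\dots,k_m$ supported inside $B$, such that
$$\int_B\langle k_a,\mathcal TY_b\rangle=\delta_{ab}.$$
Let $\eta>0$. The fields $Y_b$ decay quadratically. We may therefore cut them off at a large radius, and near their poles, so that $\|\Delta_L^{\rm eucl}Y_b\|_{L^2(x>0)}<\eta$. For large $n$ we regard $Y_b$ and $k_a$ as objects on $M$. Then $Y_b\tau=0$ exactly.

**The estimate.** Take $n$ large, and then take a small neighbourhood $\mathcal O$ of $(g_0,W_0)$. Let $(g,W),(g',W')\in\mathcal O$ with $g'=g+\sum t_ak_a$, and put $V=W'-W$. We work in the rescaled units. By interior estimates, $W'$ is $C^2$-close to $W_\infty$ on $B$. By (16),
$$(b_{g'}-b_g)(W',Y_b)=-b_g(V,Y_b)=2\int\langle V,\Delta_LY_b\rangle.$$
As a vector indexed by $b$, the left side differs from $t$ by at most $|t|/2$. Hence $|t|\le C\eta\|V\|$.

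Subtracting the two limit equations gives, with all operators taken for $g$,
$$\Delta_LV=\sqrt\kappa\,\frac{|LW'|-|LW|}{|\tau|}\,d\tau+E,\qquad\operatorname{supp}E\subset B,\qquad|E|\le C|t|.$$
The norms $\|V\|$ and $\|x^2E\|$ scale in the same way. So Proposition 4 gives
$$\|V\|\le C|t|+C_n|\Pi V|.$$
In both estimates, $C$ is independent of $\eta$ and $n$. Choosing $\eta$ small yields (15), and Lemma 7 applies. ∎

### Proof of Proposition 6 when $\Sigma=\emptyset$

Let $\alpha=\sqrt\kappa\,d\tau/|\tau|$. Restrict $g$ to a dense $G_\delta$ set of non-special metrics. Let $\mathcal Z$ consist of the homogeneous limit solutions of norm one for a fixed $L^2$ inner product. Topologize $\mathcal Z$ by
$$(g,\ W,\ 1_{\{LW\neq0\}})\in C^\infty\times C^1\times L^1.$$
The last entry is a Borel function of the first two, so $\mathcal Z$ is Borel.

View $s=LW$ and $y=LY$ as endomorphisms. The limit equation reads
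$$\int\big(\tfrac12\operatorname{tr}(sy)+|s|\,\alpha(Y)\big)d\mu_g=0\quad\text{for all }Y. \tag{17}$$
Fix $(g_0,W_0)\in\mathcal Z$. Put $e=s/|s|$ where $s\ne0$, and $e=0$ elsewhere. The operator
$$\mathcal AV=\Delta_LV-\langle e,LV\rangle\alpha$$
is Fredholm of index zero from $W^{2,p}$ to $L^p$, where $p>3$. Its kernel contains $W_0$; let the kernel have dimension $m+1$. By elliptic regularity, its cokernel consists of the fields $Y\in\bigcap_{q<\infty}W^{1,q}$ such that
$$\operatorname{div}T=0,\qquad T=\tfrac12y+\alpha(Y)e.$$
The formal variation of (17) under a metric variation $k$, viewed as an endomorphism, is
$$\Lambda(k,Y)=\int\operatorname{tr}(T\,\delta s)+\tfrac12\operatorname{tr}(s\,\delta y)+\tfrac12(\operatorname{tr}k)\operatorname{tr}(sT).$$

**Transversality.** Suppose that $Y$ is in the cokernel and $\Lambda(\cdot,Y)=0$. We show that $Y=0$. Conformal variations leave $s$ and $y$ unchanged, so $\langle e,T\rangle=0$. Hence $\int|T|^2=\frac12\int\langle T,LY\rangle=0$. That is,
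$$y=-2\alpha(Y)e.$$
On the interior of $\{s=0\}$, the field $Y$ is conformal Killing, and hence zero.

On $\{s\ne0\}$ all these objects are smooth. We have $\delta y=([y,k]+\mathcal L_Yk)^\circ$, and $s$ commutes with $y$. So $\Lambda(\cdot,Y)=0$ says that $\int\operatorname{tr}(s\,\mathcal L_Yk)=0$ for all symmetric $k$. Because $s$ and $y$ commute, $\mathcal L_Ys$ is symmetric. Therefore $\mathcal L_Ys=-(\operatorname{div}Y)s$, and so $\mathcal L_Ye=0$.

If $Y\neq0$ somewhere in $\{s\neq0\}$, take coordinates there with $Y=\partial_{z_1}$. Then $e$ is independent of $z_1$. Integrating $(g_0^{-1}\partial_{z_1}g_0)^\circ=-2\alpha(Y)e$ shows that $g_0$ has the form (a), a contradiction. By continuity, $Y=0$ on $M$.

We can therefore choose $k_0,\dots,k_m$ such that the functionals $\Lambda(k_a,\cdot)$ form a basis of the dual of the cokernel. Let $\Pi$ be the orthogonal projection onto $\ker\mathcal A\cap W_0^\perp\cong\mathbb R^m$.

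**The estimate.** Suppose that (15) fails in every neighbourhood of $(g_0,W_0)$. Take a sequence of violating pairs, and divide $(t,W'-W)$ by $|t|+\|W'-W\|_{C^1}$. By $W^{2,p}$ estimates, the quotients subconverge in $\mathbb R^{m+1}\times C^1$ to some $(t,V)\neq0$, with $\Pi V=0$ and $V\perp W_0$.

We may pass to the limit in the difference quotients of (17). On $\{LW_0\ne0\}$ this follows by dominated convergence. On $\{LW_0=0\}$, our choice of topology ensures that both $s$ and $s'$ vanish outside a set whose measure tends to zero. We obtain
$$\int\langle\mathcal AV,Y\rangle=\sum_at_a\Lambda(k_a,Y)\quad\text{for all }Y.$$
Taking $Y$ in the cokernel gives $t=0$. Then $V\in\ker\mathcal A\cap W_0^\perp$ and $\Pi V=0$, so $V=0$. This contradiction proves (15), and Lemma 7 applies. ∎

## 7. Proofs of the theorems

Define $\mathcal G$ to be the set of pairs $(g,\tau)$ such that

* $\tau$ is regular and $g$ has no conformal Killing field,
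* $(g,\tau)$ is rigid,
* the only homogeneous limit solution is zero.

By Lemmas 1(b) and 2, $\mathcal G$ is open. By Lemmas 2 and 8 and Proposition 6, its slice at each regular $\tau$ is dense.

We recall the standard facts about the first equation of (1); see [M1, §2], [R] and [N1, §2]. If $\{\tau=0\}$ has measure zero and $S\not\equiv0$ is continuous, the equation with $S$ in place of $\sigma+LW$ has a unique positive solution $\operatorname{Lich}(S)$. It lies below every positive supersolution. The linearization is conformally equivalent to the invertible operator $-8\Delta_{\hat g}+4\kappa\tau^2+8\varphi^{-12}|S|^2$. So $\operatorname{Lich}(S)$ depends in a $C^1$ way on $(g,\tau,S)$. Note also that $\|\sigma+LW\|_{L^2}\ge\|\sigma\|_{L^2}$.

**Proof of Theorem A.** Suppose the bound fails along a sequence $(g_n,\tau_n)\to(g,\tau)\in\mathcal G$ with $\sigma_n$ bounded. Lemma 1(a) then produces a nonzero homogeneous limit solution, contrary to the definition of $\mathcal G$.

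If in addition $\sigma_n\to\sigma\neq0$, the bound makes $W_n$ subconverge in $C^1$. Then $\varphi_n=\operatorname{Lich}(\sigma_n+LW_n)$ converges to a positive function, and elliptic regularity gives smooth convergence. ∎

**Proof of Theorem B.** (1) Let
$$\mathcal B=\{\sigma:\ J(\sigma)\in\operatorname{Ran}\mathcal P\}.$$
This is a closed subspace. The map $J$ sends smooth trace-free tensors onto smooth pairs of sections of $\mathfrak S$. Every smooth trace-free tensor has the form $\sigma+LW$, and $J(LW)\in\operatorname{Ran}\mathcal P$. So $\mathcal B$ has infinite codimension by Lemma 2.

Suppose that solutions exist for $\lambda_n\sigma$, with $\sigma\ne0$ and $|\lambda_n|\to\infty$. Lemma 1(a) gives a limit solution $W$ for some multiple $c\sigma$, with $(c,W)\neq0$. Since $(g,\tau)\in\mathcal G$, we have $c\ne0$. By Lemma 3, $\sigma\in\mathcal B$.

(2) For $\sigma\ne0$, the solutions of (1) correspond to the fixed points of the compact $C^1$ map
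$$\Phi_\sigma:C^0(M)\to C^0(M),\qquad\Phi_\sigma(\varphi)=\operatorname{Lich}\big(\sigma+L\Delta_L^{-1}(\kappa\varphi^6d\tau)\big).$$
The degree of (1) means the degree of $I-\Phi_\sigma$ on a large ball. Join $\sigma$, through nonzero TT-tensors, to a tensor for which part (1) gives no solution. Theorem A bounds the fixed points along this path, so the degree is zero. A nondegenerate solution has local index $\pm1$, so it cannot be the only one.

(3) Let $\omega>0$ be a first eigenfunction of $-8\Delta+R$. For a suitable $C$, the function $C\|S\|_\infty^{1/4}\omega$ is a supersolution. So $\operatorname{Lich}$ extends continuously by $\operatorname{Lich}(0)=0$, and
$$\|\Phi_\sigma(\varphi)\|_\infty\le C\big(\|\sigma\|_\infty+\|\varphi\|_\infty^6\big)^{1/4}.$$
By homotopy, the degree on large balls is also zero for $\sigma=0$.

For small $r$ and $\|\sigma\|_\infty\le r^6$, the map $\Phi_\sigma$ sends the closed ball of radius $r$ into its interior. The degree on this ball is therefore one. By excision, there is one fixed point with $\|\varphi\|_\infty<r$ and another with $\|\varphi\|_\infty>r$. The second is always a positive solution. The first is a positive solution when $\sigma\ne0$. ∎

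**Proof of Theorem C.** Consider the seed data with $(g,\tau)\in\mathcal G$ and $\sigma\ne0$ for which all solutions are nondegenerate. By the compactness just proved, this set is open, and each of its elements has finitely many solutions. If $\tau$ changes sign, their indices $\pm1$ sum to zero, so their number is even.

For density, we may start with $(g,\tau)\in\mathcal G$, $\sigma\ne0$ and $g$ non-special. Parametrize $\sigma$ as the TT part of an arbitrary symmetric tensor $Q$. After a translation of $W$, system (1) becomes the vacuum constraints for
$$\hat g=\varphi^4g,\qquad\hat K=\varphi^{-2}(Q^\circ+LW)+\tfrac\tau3\hat g.$$
For fixed $(\varphi,W)$, variations of $(g,\tau,Q)$ produce all variations of $(\hat g,\hat K)$.

Suppose that a nonzero element of the cokernel of the linearization in $(\varphi,W)$ annihilates all these variations. It then gives a nonzero element of the kernel of the adjoint linearized constraint operator. By Moncrief's theorem [Mo], such an element is the restriction of a Killing field of the vacuum development. So $g$ would be special of type (b), a contradiction.

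By compactness of the solution set, a single finite-dimensional family of variations of $(g,\tau,Q)$ therefore makes the total linearization surjective at every solution, for all small parameter values. By Sard's theorem, all solutions are nondegenerate for almost every small parameter value. ∎
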